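# A genus bound for zeros of polyanalytic polynomials, and the maximal valence of harmonic polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lundberg, Rosen and Zhang proved that a polynomial $f(z,\bar z)$ of bidegree $(n,m)$, $n>m$, with finitely many zeros has at most $(4m+1)n-5m$ of them. We strengthen this to $2mn+3(n-m)+2g-2$, where $g\le (n-1)(m-1)$ is the geometric genus of $f$. For $g=0$ the new bound is attained in every bidegree. An affine version of the argument shows that the maximal number of zeros of a harmonic polynomial $p+\bar q$ with $\deg p=n>\deg q=m$ is exactly $mn+2n-m-\gcd(m,n)$.

## 1. Introduction

Throughout, $n>m\ge1$ unless stated otherwise. For $f\in\mathbb C[z,w]$ with $\deg_zf=n$ and $\deg_wf=m$, let $N(f)$ be the number of isolated zeros of $f(z,\bar z)$ in $\mathbb C$.

### Previous results

**General polynomials.** For $f$ with finite zero set, Lundberg, Rosen and Zhang [LRZ] proved
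$$N(f)\le(4m+1)n-5m. \tag{1}$$
They gave examples with $(4m+1)(n-m)$ zeros for large $n$. One also has $N(f)\le n^2+m^2$ [KLP, LRZ].

**Harmonic polynomials.** Let $V(n,m)$ be the maximal number of zeros of $p+\bar q$ with $\deg p=n$ and $\deg q=m$. The problem of determining it goes back to Sheil-Small.

- Wilmshurst [W] proved $V(n,m)\le n^2$, with equality for $m=n-1$. He conjectured that $V(n,m)=3n-2+m(m-1)$.
- Khavinson–Świątek [KS] and Geyer [G] proved $V(n,1)=3n-2$.
- Lee, Lerario and Lundberg [LLL] disproved Wilmshurst's conjecture (see also [HLLM, LS]) and conjectured that $V(n,m)\le 2m(n-1)+n$.

The best known upper bound was the minimum of $n^2$ and (1). General lower bounds were $m^2+m+n$ [KLS] and $\lceil n\sqrt m\rceil$ [Lu].

**Rational functions.** For rational functions $R,S$ of degrees $n,m$, the equation $R=\bar S$ falls under (1). For $m=1$ the sharp bound $5n-5$ is due to Khavinson–Neumann [KN] and Rhie [Rh].

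### New results

Let $g(f)$ be the sum of the geometric genera of the curves defined by the irreducible factors of $f$, counted with multiplicity.

**Theorem 1.** *Every $f$ of bidegree $(n,m)$ satisfies*
$$N(f)\le 2mn+3(n-m)+2g(f)-2 .$$

The right side equals
$$(4m+1)n-5m-2\big[(n-1)(m-1)-g(f)\big].$$
By the genus formula in $\mathbb P^1\times\mathbb P^1$, applied to each factor, the bracket is nonnegative. For $m\ge2$ it is positive unless $f$ is irreducible and defines a smooth curve in $\mathbb P^1\times\mathbb P^1$. So Theorem 1 contains (1), and for $m\ge 2$ it is strictly stronger for every singular or reducible curve. It also needs no finiteness hypothesis.

For harmonic polynomials and for rational functions we replace (1) by the exact maximum.

**Theorem 2.** *For all $n>m\ge1$,*
$$V(n,m)=mn+2n-m-\gcd(m,n).$$

This lowers the coefficient of $n$ from $4m+1$ to $m+2$, and it proves the conjecture of [LLL]. The value exceeds Wilmshurst's by $(m-1)(n-m-1)+1-\gcd(m,n)$. Hence his conjecture is true exactly when $m=1$, $m=n-1$ or $(n,m)=(4,2)$.

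**Theorem 3.** *For rational functions $R,S$ of degrees $n>m\ge1$, the maximal number of isolated solutions of $R(t)=\overline{S(t)}$ in $\mathbb P^1$ is exactly*
$$2mn+3(n-m)-2 .$$
*In every bidegree, equality holds in Theorem 1 for some $f$ with $g(f)=0$.*

We also determine the unrestricted maximum in a range of bidegrees. Let $M(n,m)$ be the maximum of $N(f)$ over all $f$ of bidegree $(n,m)$ with finite zero set.

**Theorem 4.** *If $m<n\le2m+1$, then $M(n,m)=n^2+m^2$. If $n>2m+1$, then $M(n,m)\ge 2mn+V(n-m,m)$.*

For smooth curves, Theorem 1 gives the same number as (1). We do not determine $M(n,m)$ for $m\ge2$ and $n>2m+1$. For large $n$, the examples of [LRZ] place it within $4m(m-1)$ of (1).

### Method

As in [LRZ], we map the curve to $\mathbb{CP}^2$ and apply a minimal genus theorem. There are three new ingredients.

1. Singular points of the curve give *negative* double points, which can be removed without adding genus.
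2. The equation $p=\bar q$ is studied through the rational curve $t\mapsto(q(t),p(t))$, rather than through the curve obtained by replacing $\bar z$ with $w$.
3. For polynomials, the braid at infinity gives a further gain.

A zero of a map between real surfaces is *nondegenerate* if the Jacobian there is nonzero. Nondegenerate zeros persist under $C^1$-small perturbations. All limits of functions below are in $C^1$ on compact sets.

## 2. Two topological inequalities

We use the following theorem of Ozsváth and Szabó [OS], which extends the Thom conjecture proved by Kronheimer and Mrowka. The Kähler case of nonnegative self-intersection, which is all we need, is in [MST].

> A connected embedded symplectic surface in a closed symplectic four-manifold has the least genus among connected, oriented, smoothly embedded surfaces in its homology class.

An immersion of a surface is *generic* if its only multiple points are transverse double points. The genus of a disconnected surface means the sum of the genera of its components.

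The next two lemmas are forms of the immersed Thom inequality (cf. [FS]) and of Rudolph's slice–Bennequin inequality [Ru]. We include proofs for completeness.

**Lemma 5.** *Let $\Gamma$ be a smooth connected complex curve in a smooth projective surface $Y$. Let $\Sigma$ be a closed oriented surface, generically immersed in $Y$ and homologous to $\Gamma$, with $\delta$ positive double points. Then $g(\Sigma)+\delta\ge g(\Gamma)$.*

*Proof.* Join the components of $\Sigma$ by thin tubes. This preserves the genus, the homology class and the double points. After an isotopy, the double points lie off $\Gamma$, and near each one the two sheets are, ignoring orientation, the coordinate axes of a holomorphic chart.

Blow up $Y$ at each negative double point. Exactly one of the two sheets there has the complex orientation. So the proper transform of $\Sigma$ has intersection number $1-1=0$ with the exceptional curve, and it remains homologous to $\Gamma$.

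At each positive double point, replace the two discs by an annulus. We obtain a connected embedded surface of genus $g(\Sigma)+\delta$, homologous to $\Gamma$ in the blown-up surface. Apply the quoted theorem. ∎

**Lemma 6.** *Let $\Sigma$ be a compact connected oriented surface, properly and generically immersed in $\{(s,y)\in\mathbb C^2:|s|\le\rho\}$, with $\delta$ positive double points. Suppose $\partial\Sigma$ is embedded and $s:\partial\Sigma\to\{|s|=\rho\}$ is an orientation-preserving $n$-fold covering. Let $y_1,\dots,y_n$ be the values of $y$ over a point of this circle, and let $\omega$ be the winding number of $\prod_{i<j}(y_i-y_j)^2$. Then*
$$2\delta-\chi(\Sigma)\ge\omega-n .$$

*Proof.* The boundary is the closure of an $n$-strand braid $\beta$ with exponent sum $\omega$. The full twist $\Delta^2$ is central, and $\Delta^2\sigma_i^{-1}$ is a positive braid for each standard generator $\sigma_i$. Hence for large $k$ the braid $\beta^{-1}\Delta^{2k}$ is a positive word, of length $\ell=kn(n-1)-\omega$.

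Extend $\Sigma$ over the annulus $\rho\le|s|\le2\rho$ by an embedded collar with one band for each letter of this word. The new boundary is the closure of $\Delta^{2k}$, which we may take to be $\{y=js^k:\ j=1,\dots,n\}$.

Now work in the total space of $\mathcal O(k)\to\mathbb P^1$, whose second chart is $(1/s,\,y/s^k)$. The sets $\{y=js^k,\ 2\rho\le|s|\le\infty\}$ are $n$ disjoint discs. Adding them gives a closed connected surface with Euler characteristic $\chi(\Sigma)-\ell+n$ and degree $n$ over $\mathbb P^1$.

The total space retracts onto $\mathbb P^1$, so this surface is homologous to the smooth connected curve $y^n=s^{kn}-1$. That curve has Euler characteristic $2n-kn(n-1)$. Lemma 5, applied in the Hirzebruch surface compactifying $\mathcal O(k)$, gives
$$\chi(\Sigma)-\ell+n-2\delta\le 2n-kn(n-1).$$
Substituting the value of $\ell$ proves the claim. ∎

## 3. From zeros to double points

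On $\mathbb P^1\times\mathbb P^1$ put $\tau(z,w)=(\bar w,\bar z)$. Its fixed set is $L=\{w=\bar z\}$. Following [LRZ], define
$$\Psi:\mathbb P^1\times\mathbb P^1\to\operatorname{Sym}^2\mathbb P^1=\mathbb{CP}^2,\qquad \Psi(z,w)=\{\bar z,w\}.$$
In affine coordinates, $\Psi=(w+\bar z,\ w\bar z)$. The fibres of $\Psi$ are the $\tau$-orbits. Off $L$, the map $\Psi$ is conjugation in one variable followed by a local biholomorphism, so it is an orientation-reversing local diffeomorphism.

We first treat degenerate zeros. The device of perturbing with both signs comes from [LRZ].

**Lemma 7.** *Let $z,w$ be holomorphic functions on a Riemann surface, and suppose $h=w-\bar z$ has at least $N$ isolated zeros. Then $h-c$ has at least $N$ nondegenerate zeros for all $c$ in some nonempty open subset of $\mathbb C$.*

*Proof.* Fix an isolated zero and a small disc around it. We claim that $h=c$ and $h=-c$ together have at least two solutions in the disc, whenever $c\neq0$ is small and lies in a fixed closed sector avoiding one exceptional real line.

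In a local coordinate, write $h=at^k-\overline{bt^k}+O(|t|^{k+1})$ with $(a,b)\ne(0,0)$. If $|a|\ne|b|$, the local degree is $\pm k\neq0$, so both equations have a solution.

Suppose $|a|=|b|$. After multiplying $h$ and $c$ by a unimodular constant, the leading term of $h$ is purely imaginary. Since $\operatorname{Im}h$ is harmonic, a holomorphic change of coordinate gives
$$\operatorname{Im}h=\operatorname{Im}t^k,\qquad \operatorname{Re}h=O(|t|^{k+1}).$$
The exceptional line is $\operatorname{Re}c=0$.

Fix a small $r>0$ and a sign $\sigma$. Choose a branch $t=\zeta^{1/k}$ on the half-plane $\sigma\operatorname{Re}\zeta\ge0$. Since the zero is isolated, $\operatorname{Re}h\ne0$ at $\zeta=\sigma r$. Let $c'\in\{c,-c\}$ have real part of this same sign.

On the segment $\zeta=\sigma x+i\operatorname{Im}c'$, $0\le x\le r$, we have $\operatorname{Im}h=\operatorname{Im}c'$. At $x=0$,
$$|\operatorname{Re}h|=O(|c|^{1+1/k})<|\operatorname{Re}c'|,$$
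while at $x=r$ we have $\operatorname{Re}h/\operatorname{Re}c'>1$. So $h=c'$ at some $x>0$. The two choices of $\sigma$ give distinct solutions, because $\operatorname{Re}t^k$ has opposite signs at them. This proves the claim.

Use disjoint discs for the $N$ zeros, and a sector avoiding all the exceptional lines. By Sard's theorem, choose a small $c$ in the sector such that both $c$ and $-c$ are regular values. One of them has at least $N$ preimages, and these persist for nearby values. ∎

A *parametrized curve* is a holomorphic map $\phi=(z,w):X\to\mathbb P^1\times\mathbb P^1$ from a compact, possibly disconnected, Riemann surface, which is generically injective on each component. Write $C=\phi(X)$ and $X^\circ=\phi^{-1}(\mathbb C^2)$.

Call $\phi$ *admissible* if neither $z$ nor $w$ is identically $\infty$ on a component, and their orders differ at every common pole. Then $h=w-\bar z:X^\circ\to\mathbb C$ is proper. Let $N(\phi)$ be its number of isolated zeros. This is finite, since the zero set is compact and real analytic.

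An admissible $\phi$ is in *general position* if:

1. the images $C_i$ of the components and their reflections $\tau C_i$ are all distinct;
2. all zeros of $h$ are nondegenerate;
3. no singular point of $C$ lies on $L\cap\mathbb C^2$.

**Lemma 8.** *An admissible $\phi$ can be put in general position, without decreasing $N(\phi)$, by translating each component by a vector $(a_i,b_i)\in\mathbb C^2$.*

*Proof.* On the $i$th component, the translation replaces $h$ by $h-c_i$, where $c_i=\bar a_i-b_i$. By Lemma 7, a nonempty open set of translations does not decrease the number of isolated zeros. We choose the translations in turn. Each of the following requirements excludes only a null set.

- The number $c_i$ is a regular value of $h$ on this component. It is also not one of the finitely many values of $h$ over singular points of $C_i$.
- The translate of $C_i$ misses a prescribed finite subset of $\mathbb C^2$. For each $j<i$, include in this subset the finite set $C_j\cap L\cap\mathbb C^2$, one point of $C_j$ and one point of $\tau C_j$.
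- The translate of $C_i$ is not $\tau$-invariant. Invariance would force $P+(-\bar c_i,c_i)\in C_i$ for a fixed $P\in\tau C_i\cap\mathbb C^2$. This is a nontrivial polynomial condition on $(c_i,\bar c_i)$.

Together these requirements give conditions 1–3. ∎

**Lemma 9.** *Let $\phi$ be in general position. Let $U=\mathbb C^2$; if $(\infty,\infty)\notin C$, we also allow $U=\mathbb P^1\times\mathbb P^1$. Let $I$ be the sum of the local intersection numbers of $C$ and $\tau C$ in $U$. Then an arbitrarily small, compactly supported perturbation makes $\Psi\circ\phi$ a generic immersion of $\phi^{-1}(U)$ with exactly*
$$\delta=\tfrac12\big(I-N(\phi)\big)$$
*positive double points.*

*Proof.* By conditions 1 and 3, the zeros of $h$ correspond bijectively to the points of $C\cap L\cap U$. At each zero, $|w'|\ne|z'|$. Hence the tangent vectors $(z',w')$ of $C$ and $(\overline{w'},\overline{z'})$ of $\tau C$ are independent, and these points contribute exactly $N(\phi)$ to $I$. The function $w+\bar z$ has nonzero Jacobian there, so $\Psi\circ\phi$ is an immersion there.

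Let $E$ be the finite $\tau$-invariant set of singular points of $C\cup\tau C$ in $U\setminus L$. On $\phi^{-1}(U\setminus E)$, the map $\Psi\circ\phi$ is an injective immersion.

Choose small disjoint balls $B_P\subset U\setminus L$ around the points $P\in E$, with $\tau B_P=B_{\tau P}$. In each ball, add a small generic holomorphic perturbation to the parametrization of each branch of $C$, cut off near the boundary. Call the result $\tilde\phi$.

The perturbations in $B_P$ and $B_{\tau P}$ are independent. Thus in $B_P$ the sheets of $\tilde\phi$ and $\tau\tilde\phi$ are immersed and meet only in transverse double points, located where the sheets are complex curves. By conservation and positivity of intersection numbers, exactly $(C\cdot\tau C)_P$ of these points involve one sheet of $\tilde\phi$ and one of $\tau\tilde\phi$.

A double point $\{x,x'\}$ of $\Psi\circ\tilde\phi$ is of one of two kinds.

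*First kind: $\tilde\phi(x)=\tilde\phi(x')$.* Two holomorphically parametrized sheets meet positively. Since $\Psi$ reverses orientation, the double point is negative.

*Second kind: $\tilde\phi(x)=\tau\tilde\phi(x')$.* Near $x'$, write $\Psi\tilde\phi=\Psi\tau\tilde\phi$. The sheet $\tau\tilde\phi$ is parametrized antiholomorphically, so it meets the sheet of $\tilde\phi$ negatively. After applying $\Psi$, the double point is positive.

Each double point of the second kind accounts for two intersections of $\tilde\phi$ with $\tau\tilde\phi$, exchanged by $\tau$. So there are $(I-N(\phi))/2$ of them. ∎

## 4. The genus bound

**Proposition 10.** *Let $\phi=(z,w)$ be a parametrized curve with total degrees $\deg w=n>\deg z=m$. The number of isolated points of $\phi^{-1}(L)$ is at most*
$$\min\{\,n^2+m^2,\ \ 2mn+3(n-m)+2g(X)-2\,\}.$$

*Proof.* For a Möbius map $\mu$, the automorphism $(z,w)\mapsto(\mu(z),\overline{\mu(\bar w)})$ preserves $L$. Since $L\not\subset C$, we can arrange that $(\infty,\infty)\notin C$. Then $\phi$ is admissible, and the number to be bounded is $N(\phi)$. By Lemma 8 we may assume general position.

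The curves $C$ and $\tau C$ have bidegrees $(n,m)$ and $(m,n)$, so $C\cdot\tau C=n^2+m^2$. Lemma 9 gives a generic immersion of $X$ in $\mathbb{CP}^2$ with
$$\delta=\tfrac12\big(n^2+m^2-N(\phi)\big)$$
positive double points. Since $\delta\ge0$, the first bound follows.

To find the degree of this immersion, take the line in $\operatorname{Sym}^2\mathbb P^1$ consisting of the pairs that contain a generic point $a$. Its equation pulls back to $(w-a)(\bar z-a)=0$, which has $n$ positive and $m$ negative zeros on $X$. So the degree is $d=n-m>0$.

Lemma 5, with $\Gamma$ a smooth plane curve of degree $d$, gives
$$g(X)+\frac{n^2+m^2-N(\phi)}2\ge\frac{(d-1)(d-2)}2 .$$
Since $n^2+m^2-d^2=2mn$, this is the second bound. ∎

**Proof of Theorem 1.** Let $X$ be the disjoint union of the normalizations of the projective curves defined by the irreducible factors of $f$, repeated according to multiplicity. Then $\deg w=n$, $\deg z=m$ and $g(X)=g(f)$. Over each isolated zero of $f(z,\bar z)$ lies at least one isolated point of $\phi^{-1}(L)$. Apply Proposition 10. ∎

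**Upper bound in Theorem 3.** By Lüroth's theorem, $(S,R)=\phi\circ T$, where $T$ is a rational function of some degree $k$ and $\phi$ is generically injective on $\mathbb P^1$. Proposition 10 with $g=0$ bounds the number of isolated solutions by
$$k\Big(\frac{2mn}{k^2}+\frac{3(n-m)}k-2\Big)\le 2mn+3(n-m)-2. \tag{2}$$
The inequality is strict if $k>1$. ∎

## 5. The affine bound

Let $\phi=(z,w)$ be a parametrized curve with $X$ connected and $\deg w=n\geq 1$. Assume that
$$z/w\to0\quad\text{at every pole of $z$ or $w$.} \tag{3}$$
In particular, $\phi$ is admissible. For $W\in\mathbb C$, let $z_1,\dots,z_n$ be the values of $z$ on the fibre $w=W$. The discriminant $\prod_{i<j}(z_i-z_j)^2$ is a nonzero polynomial in $W$. Let $D$ be its degree.

**Proposition 11.** *Under these assumptions, $N(\phi)\le 2n+D-\chi(X^\circ)$.*

*Proof.* Translations preserve (3) and $D$, so we may assume general position.

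*Step 1: the double points.* By (3), $z_i=o(|W|)$ as $W\to\infty$. Hence the equation $\prod_i(Z-z_i)=0$ of $C$ has the form
$$Z^n+(\text{terms of total degree}<n\text{ in }Z,W)=0 .$$
The equation of $\tau C$ has leading form $W^n$. The closures of the two affine curves in the projective plane therefore do not meet at infinity. By Bézout's theorem, $I=n^2$ for $U=\mathbb C^2$.

Lemma 9 now perturbs the map
$$(s,y)=(w+\bar z,\ w\bar z):X^\circ\to\mathbb C^2$$
to a generic immersion with $2\delta=n^2-N(\phi)$.

*Step 2: the boundary.* Choose a compact set $K\subset X^\circ$ containing the support of the perturbation, such that outside $K$ the map $\phi$ is injective and
$$|z|\le|w|/4,\qquad |dz|<|dw| .$$
This is possible by (3). Take $\rho$ larger than both $|z|+|w|$ and the perturbed $|s|$ on $K$.

For $0\le\lambda\le1$ put $s_\lambda=w+\lambda\bar z$. These maps form a proper homotopy, and they are orientation-preserving local diffeomorphisms outside $K$. So each is an $n$-fold covering over $\{|s|\ge\rho\}$.

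Let $\Sigma=\{|s_1|\le\rho\}\subset X^\circ$. The rest of $X^\circ$ consists of annular ends. Thus $\Sigma$ is compact and connected, and $\chi(\Sigma)=\chi(X^\circ)$.

*Step 3: the winding number.* For $|s|=\rho$, let $z_1^\lambda,\dots,z_n^\lambda$ be the values of $z$ on the fibre $s_\lambda=s$. They are distinct: two points of the fibre with the same $z$ would have the same $w$, contrary to injectivity.

Hence the winding number of $\prod_{i<j}(z_i^\lambda-z_j^\lambda)^2$ along $|s|=\rho$ does not depend on $\lambda$. At $\lambda=0$ it equals $D$, since the discriminant has no zeros in $|W|\ge\rho$.

Take $\lambda=1$ and drop the superscript. Then $y_i=(s-\bar z_i)\bar z_i$, so
$$y_i-y_j=(\bar z_i-\bar z_j)(s-\bar z_i-\bar z_j).$$
Since $|z_i|\le\rho/3$, the quotient $(s-\bar z_i-\bar z_j)/s$ has positive real part. So the $y_i$ are distinct, and $\prod_{i<j}(y_i-y_j)^2$ has winding number
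$$\omega=n(n-1)-D .$$
Lemma 6 gives $n^2-N(\phi)-\chi(X^\circ)\ge n(n-1)-D-n$, which is the claim. ∎

**Upper bound in Theorem 2.** Write the harmonic polynomial as $p-\bar q$, and put $e=\gcd(m,n)$. It has finitely many zeros [W], say $N$. By Lemma 7, after changing $p$ by a constant, it has at least $N$ nondegenerate zeros.

Near $t=\infty$ use the coordinate $u=p(t)^{1/n}$, and expand
$$q=Q(u)=b_mu^m+b_{m-1}u^{m-1}+\cdots,\qquad b_m\ne0 .$$
Adding a small multiple of $t^{m-1}$ to $q$, we may assume $b_{m-1}\ne0$. The $N$ nondegenerate zeros persist.

Let $\zeta\ne1$ be an $n$th root of unity. Then $Q(u)-Q(\zeta u)$ has exact order of growth $m$ if $\zeta^m\ne1$, and exact order $m-1$ if $\zeta^m=1$. The second case occurs for $e-1$ values of $\zeta$.

It follows that $\phi=(q,p)$ is generically injective. Its discriminant grows like $|u|^{n[m(n-1)-(e-1)]}$, and $|W|=|u|^n$, so
$$D=m(n-1)-e+1 .$$
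Proposition 11 with $X^\circ=\mathbb C$ gives
$$N\le2n+D-1=mn+2n-m-e. \qquad∎$$

## 6. Extremal examples

### 6.1. Harmonic polynomials: completion of Theorem 2

As in [W, LLL, Lu], we use a harmonic polynomial whose imaginary part vanishes on a union of lines. For $\varepsilon>0$ put
$$h_0(t)=\operatorname{Im}\big((1+t)^m\big)+\varepsilon t^n .$$
It has the form $p+\bar q$ with degrees $n$ and $m$. For $1\le j\le n-1$ let
$$\theta_j=\pi j/n,\qquad Q_j(r)=\operatorname{Im}\big((1+r\exp(i\theta_j))^m\big).$$
For real $r$,
$$h_0\big(r\exp(\pm i\theta_j)\big)=\pm Q_j(r)+(-1)^j\varepsilon r^n. \tag{4}$$
A simple root $r\neq0$ of (4) gives a nondegenerate zero of $h_0$. Indeed, $\operatorname{Im}h_0=\varepsilon\operatorname{Im}t^n$ vanishes along the line and has nonzero normal derivative there.

We find three groups of zeros. As before, $e=\gcd(m,n)$.

*Zeros at bounded distance.* As $r$ runs over $\mathbb R$, the argument of $1+r\exp(i\theta_j)$ increases from $\theta_j-\pi$ to $\theta_j$, with positive derivative. So $Q_j$ has $m$ simple real roots if $n\nmid jm$, and $m-1$ if $n\mid jm$. The second case occurs for $e-1$ values of $j$. One root is always $r=0$.

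For small $\varepsilon$, the other roots give $(m-1)(n-1)-(e-1)$ nondegenerate zeros of $h_0$, all different from $0$.

*Distant zeros.* Let $\kappa r^\nu$ be the leading term of $Q_j$, so $\nu<n$. Choose the sign in (4) so that $\pm\kappa$ and $(-1)^j$ have opposite signs. Substitute $r=\varepsilon^{-1/(n-\nu)}x$ and multiply by $\varepsilon^{\nu/(n-\nu)}$. As $\varepsilon\to0$, expression (4) tends to
$$\pm\kappa x^\nu+(-1)^jx^n ,$$
which has a simple positive root. This gives $n-1$ further nondegenerate zeros. They lie on distinct rays and tend to infinity as $\varepsilon\to0$.

*Zeros near the origin.* Fix such a small $\varepsilon$. Let $T$ be a monic real polynomial of degree $n$ with $n$ distinct real roots. For $\eta>0$ put
$$h_\eta(t)=\operatorname{Im}\big((1+t)^m\big)+\varepsilon\eta^nT(t/\eta). \tag{5}$$
Since $h_\eta\to h_0$ as $\eta\to0$, the zeros found so far persist.

Substitute $t=\eta x+i\eta^ny$ with $x,y$ real. Then
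$$\eta^{-n}\operatorname{Re}h_\eta\to my+\varepsilon T(x),\qquad \eta^{1-2n}\operatorname{Im}h_\eta\to\varepsilon yT'(x).$$
Eliminating $y$ from the limiting system gives $T(x)T'(x)=0$, which has $2n-1$ simple real roots. So $h_\eta$ has $2n-1$ more nondegenerate zeros, tending to $0$ with $\eta$.

The total is
$$(m-1)(n-1)-(e-1)+(n-1)+(2n-1)=mn+2n-m-e .$$
This proves Theorem 2, with an extremal example all of whose zeros are nondegenerate. ∎

### 6.2. Rational functions: completion of Theorem 3

Put $d=n-m$. We need $2m^2+2md+3d-2$ solutions.

**Step 1.** We find $R$ of degree $n$ such that, with $S=t^m$:

- the equation $R=\bar S$ has at least $2md+3d-2$ nondegenerate solutions in $\mathbb C\setminus\{0\}$;
- the values $(R/S)(0)$ and $(S/R)(\infty)$ are finite and do not have modulus $1$.

For $d=1$, take $R=t^{m+1}$. The solutions are the $(2m+1)$th roots of unity, and $|R'|\ne|S'|$ there.

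Let $d\ge2$. Take example (5) with degrees $(d,1)$, multiply it by $-2m$, and slightly perturb its leading coefficient. This gives a polynomial $G$ of degree $d$, with nonreal leading coefficient $c$, such that $G(u)-2m\operatorname{Im}u$ has $3d-2$ nondegenerate zeros. For small $\eta>0$ put
$$\xi=\frac{t-1}{t+1},\qquad P=\eta\,G(\xi/\eta),\qquad R=t^m\,\frac{1-iP}{1+iP}.$$
At $t=0$ and $t=\infty$ the value of $P$ is large and nonreal. So $R$ has degree $n$, and the second requirement holds.

With $\theta=\arg t$, the equation $R=\bar S$ becomes
$$P\cos m\theta=\sin m\theta. \tag{6}$$

Near $t=1$ we have $\theta=2\operatorname{Im}\xi+O(|\xi|^3)$. Put $\xi=\eta u$ and divide (6) by $\eta$. The limit is $G(u)=2m\operatorname{Im}u$, which gives $3d-2$ nondegenerate solutions tending to $1$.

Near the rays $\cos m\theta=0$, write (6) as the real system
$$\cot m\theta=\operatorname{Re}(1/P),\qquad \operatorname{Im}(\eta^{1-d}/P)=0 .$$
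Its limit is $\cot m\theta=0$, $\operatorname{Im}\big(1/(c\xi^d)\big)=0$. The first equation defines $2m$ rays from $0$, none passing through $\pm1$. Since $c$ is not real, the second defines $d$ circles through $\pm1$.

Each circle encloses $0$, so it meets each ray once, transversally. This gives $2md$ more nondegenerate solutions.

**Step 2.** We create $m^2$ solutions near each of $0$ and $\infty$.

Write $R=R_1/R_2$ and $S=S_1/S_2$ in lowest terms, with $R_2(0)=S_2(0)=1$. Then
$$R_1=at^m+O(t^{m+1}),\qquad S_1=bt^m+O(t^{m+1}),\qquad |a|\ne|b| .$$
There is a harmonic polynomial $H=t^m+(\text{terms of lower degree})$ with $m^2$ nondegenerate zeros. For $m=1$ take $H=t$; otherwise use §6.1 with degrees $(m,m-1)$.

The real-linear map $v\mapsto av-\overline{bv}$ is invertible. Hence
$$aH-\overline{bH}=\big(at^m+\alpha(t)\big)-\overline{\big(bt^m+\beta(t)\big)}$$
also has $m^2$ nondegenerate zeros. Here $\alpha$ and $\beta$ are polynomials of degree less than $m$.

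Add $\varepsilon^m\alpha(t/\varepsilon)$ to $R_1$ and $\varepsilon^m\beta(t/\varepsilon)$ to $S_1$. For small $\varepsilon>0$ this is a small perturbation, which preserves the degrees and the leading terms at infinity. The new functions satisfy
$$\varepsilon^{-m}(R-\bar S)(\varepsilon u)\to aH(u)-\overline{bH(u)} .$$
So we gain $m^2$ nondegenerate solutions near $0$ and keep those from Step 1.

Now replace $t,R,S$ by their reciprocals and repeat. This gives $m^2$ more solutions near $\infty$. The total is $2mn+3d-2$, as required.

Finally, this extremal pair $(S,R)$ is generically injective, because (2) is strict for $k>1$. Apply the Möbius normalization from Proposition 10, followed by Lemma 8. The image is then an irreducible rational curve of bidegree $(n,m)$ meeting $L$ in exactly $2mn+3d-2$ points, all in $\mathbb C^2$. Its defining polynomial attains equality in Theorem 1. ∎

### 6.3. Proof of Theorem 4

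The bound $M(n,m)\le n^2+m^2$ is known, and it also follows from Proposition 10. For the lower bounds we combine §6.1 with a configuration of circles and rays like the one in [LRZ].

Put $d=n-m$ and $\mu=\min(m,d-1)$. By §6.1, choose $p+\bar q$ with $p$ monic of degree $d$, with $\deg q=\mu$, and with $V(d,\mu)$ nondegenerate zeros. If $d=1$, take $p=z$ and $q=0$, and set $V(1,0)=1$.

Let $A(s)=\prod_{j=1}^m(1-s/j)$. For $\eta>0$ define
$$F(z)=p(z)A(\eta^2|z|^2)+\overline{q(z)}+\kappa\bar z^{\,m},\qquad 
\kappa=\begin{cases}\eta^{\,m-d+1/2},&m\ge d,\\ 0,&m<d.\end{cases}$$
This polynomial has bidegree $(n,m)$. As $\eta\to0$ it tends to $p+\bar q$, so it has $V(d,\mu)$ nondegenerate zeros in a fixed disc.

Next put $z=\zeta/\eta$. On compact subsets of $\{\zeta\ne0\}$,
$$F/p=A(|\zeta|^2)+\sigma\big(c\,\bar\zeta^{\,m}\zeta^{-d}+o(1)\big),$$
where $c\ne0$ is a constant, $\sigma=\eta^{1/2}$ if $m\ge d$, and $\sigma=\eta^{d-m}$ if $m<d$.

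The real part tends to $A(|\zeta|^2)$, which vanishes simply on $m$ circles centred at $0$. The imaginary part, divided by $\sigma$, tends to $\operatorname{Im}(c\,\bar\zeta^{\,m}\zeta^{-d})$, which vanishes simply on $2n$ rays from $0$. Their intersections give $2mn$ further nondegenerate zeros.

The top-degree part of $F$ is a nonzero multiple of $z^n\bar z^m$, so $F$ is proper. Subtracting a small regular value makes its zero set finite and keeps all the zeros found. Therefore
$$M(n,m)\ge2mn+V(d,\mu).$$
If $n>2m+1$, then $\mu=m$, which gives the second assertion. If $n\le2m+1$, then $\mu=d-1$, and the right side is $2mn+d^2=n^2+m^2$. ∎
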